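\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{M-curves of large degree with deep nests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
A real plane algebraic curve of degree $m=2k$ or $2k+1$ has a deep nest if the greatest depth of its nests is $k-1$. For such curves, Hilbert's sixteenth problem asks how the empty ovals can be distributed among the $k-1$ levels of the nest. We prove that any $r$ levels of an $M$-curve contain together at most $m^2/4+O(r^2m\log^6m)$ empty ovals. For fixed $r$, this is asymptotically one half of all the ovals, and the constant is sharp. We deduce that at least $m^{1/2-o(1)}$ levels are occupied, and we find all limit distributions of ovals in the $r$ outermost and in the $r$ innermost levels.
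\end{abstract}

\section{Introduction}
Consider a non-singular real algebraic curve $A$ of degree $m$ in the projective plane, and put $g=(m-1)(m-2)/2$, $k=\lfloor m/2\rfloor$. By Harnack's theorem, $\R A$ has $g+1-\delta$ components with $\delta\geq0$; the {\em $M$-curves\/} are those with $\delta=0$. The components are ovals, apart from one pseudo-line $\mathcal J$ when $m$ is odd. A {\em nest of depth $d$\/} consists of $d$ ovals whose interiors are totally ordered by inclusion. A curve with a nest of depth $k$ has no further oval. We study the next case, where the greatest depth is $k-1$, and say then that $A$ has a {\em deep nest\/}.

By Bezout's theorem, such a curve has exactly $k-2$ non-empty ovals, and they are nested. The {\em level\/} of an empty oval is the number of ovals surrounding it. If $n_i$ is the number of empty ovals of level $i$, the isotopy type of $\R A$ is given by the sequence $(n_0,\dots,n_{k-2})$. In degree 9, for instance, it is $\langle\mathcal J\amalg n_0\amalg1\langle n_1\amalg1\langle n_2\rangle\rangle\rangle$ in Viro's notation.

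Hilbert \cite{hi} constructed $M$-curves with deep nests in all degrees. The sequences realized by $M$-curves are known for $m\leq7$, and two cases were left open for $m=8$ in \cite{or2}. For $m=9$, prohibitions are due to Korchagin \cite{ko}, Orevkov \cite{or3} and Fiedler-Le Touz\'e \cite{flt}. The last two papers exclude schemes in which one level has almost no ovals. Our starting point is the question they suggest in arbitrary degree: how far can the ovals concentrate in a few levels?

Orevkov's complex orientation formulas \cite{or1}, and his inequalities for the number of jumps over $\mathcal J$ \cite{or3}, are not limited to small degrees. However, they involve data finer than the isotopy type. As far as we know, the best bound on the size of the $n_i$ has been the following. For even $m$, the Petrovsky inequalities \cite{pe}, as strengthened by Arnold \cite{ar}, give $n_i\leq 3m^2/8+O(m)$. For odd $m$, we know of nothing that improves the leading term $m^2/2$ of Harnack's bound.

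We show that the true leading term is $m^2/4$, for both parities, and that it bounds the sum over any fixed number of levels. Hilbert's curves turn out to be asymptotically extremal. We have not computed the constant in the error term, and we obtain no new prohibition in degrees 8 and 9. The proof uses holomorphic functions in an essential way, and we claim nothing for pseudoholomorphic curves.

We project the curve from a point inside the nest. If $\delta$ is small, the projection has few non-real branch points; Gayet and Welschinger \cite{gw} used this fact to show that nearly maximal curves are rare. We combine it with the Schwarz lemma for triples of branches, and with a length-area argument in the manner of Ahlfors \cite{ah}. The treatment of many moving points, scale by scale, was inspired by Yamanoi's work in value distribution theory \cite{ya}.

The following classical results will be used. Let $\rho$ be the density of the hyperbolic metric (of curvature $-1$) of $\C\setminus\{0,1\}$. For a holomorphic function $\lambda$ omitting $0$ and $1$, put $\|\lambda'\|=\rho(\lambda)|\lambda'|$. The {\em shape\/} of three holomorphic functions $u,v,w$ with everywhere distinct values is $\lambda=(v-u)/(w-u)$; the norm $\|\lambda'\|$ does not depend on their order.

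\begin{description}
\item[Schwarz-Pick lemma and Landau's inequality] (see \cite{he}):
{\em If a holomorphic, possibly multivalued, function $\lambda$ omits $0$ and $1$ in a plane domain, then $\|\lambda'\|$ is at most the hyperbolic density of that domain. Moreover, with an absolute constant $C$,}
\begin{equation}\label{landau}
|\lambda'/\lambda|\leq C\,(1+|\log|\lambda||)\,\|\lambda'\|.
\end{equation}
\item[Trudinger's inequality] \cite{tr}:
{\em Fix a bounded Lipschitz plane domain and a disc in it. If $\int|\nabla f|^2\leq K$, and $|f|\leq K$ on the disc, then the mean of $e^f$ over the domain is bounded in terms of $K$.}
\item[Vapnik-Chervonenkis theorem] \cite{vc}:
{\em For a measure of mass at most $K$ on $\C$ and $\varepsilon>0$, there is a finite set, of cardinality bounded in terms of $K/\varepsilon$, which meets every disc and every round annulus of mass at least $\varepsilon$.}
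\end{description}

\section{Restrictions}

\subsection{Definitions and results}
From now on, $A$ has degree $m\geq5$, a deep nest, and $g+1-\delta$ real components. The letters $C$, $c$ and the symbol $O$ refer to positive absolute constants. We write $f\asymp f'$ if $1/C\leq f/f'\leq C$.

\begin{definition}
For a non-empty set $S$ of levels, put
$$D(S)=\{\,|i-i'|:i,i'\in S\,\}\cup\{\,i+i'+m-2k:i,i'\in S\,\}.$$
\end{definition}
If $|S|=r$, then $|D(S)|\leq r^2+1$. If moreover $S$ is an arithmetic progression, then $|D(S)|\leq3r$.

\begin{theorem}
For every non-empty set $S$ of levels,
$$\sum_{i\notin S}n_i\ \geq\ \frac{m^2}4-C\,|D(S)|\,(m+\delta)\log^6m.$$
In particular, any $r$ levels of an $M$-curve with a deep nest contain together at most $m^2/4+Cr^2m\log^6m$ empty ovals. For consecutive levels, $r^2$ may be replaced by $r$.
\end{theorem}

Thus the empty ovals of an $M$-curve with a deep nest occupy at least $c\sqrt m/\log^3m$ levels, and they cannot be confined to $cm/\log^6m$ consecutive levels. A curve whose empty ovals occupy only $r$ levels is far from maximal: $\delta\geq cm^2/(r^2\log^6m)-m$. The next theorem shows that the constant $1/4$ is sharp.

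\begin{theorem}
Fix $r\geq1$. As $A$ ranges over the $M$-curves with deep nests and $m\to\infty$, the limit points of $(n_0,\dots,n_{r-1})/g$ form exactly the simplex
$$t_0,\dots,t_{r-1}\geq0,\qquad t_0+\dots+t_{r-1}\leq1/2.$$
The same holds for the $r$ innermost levels.
\end{theorem}

Theorem 1 comes from a statement about jumps in a pencil of lines. Fix a nest $O_0,\dots,O_{k-2}$, with $O_0$ empty. By {\em the nest\/} we shall mean the union of these ovals, together with $\mathcal J$ if $m$ is odd. The other ovals are called {\em small\/}. Choose real affine coordinates in which the lines $x=\mathrm{const}$ pass through a point inside $O_0$. After a small perturbation of $A$, we may assume that the line at infinity is transverse to $A$, and that the projection $x$ has $m(m-1)$ simple ramification points, with distinct images. Let $Y(x)$ be the set of ordinates of the points of $A$ over $x\in\C$.

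For real $x$, at least $m-2$ of these points, counted with multiplicity, lie on the nest. Hence every small oval carries exactly two ramification points. The {\em position\/} of such a point is the number of points of the nest below it on its vertical line.

\begin{definition}
A {\em gap\/} is a component of the set of $x\in\R$ for which $Y(x)\not\subset\R$. If both ends of a gap are images of ramification points lying on small ovals, the gap is a {\em jump\/}, and its {\em width\/} is the absolute difference of the two positions (possibly $0$).
\end{definition}

\begin{theorem}
Let $D$ be a finite set of non-negative integers containing $0$. The number of jumps whose width is not in $D$ is at least
$$\binom m2-C\,|D|\,(m+\delta)\log^6m.$$
\end{theorem}

A ramification point is {\em bad\/} if it does not lie on a small oval. Let $Z\subset\C$ be the projection of the set of bad points. It is invariant under conjugation and contains all non-real branch values. Counting the small ovals gives
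$$|Z|\leq s:=3m+2\delta.$$

A {\em sheet\/} is a holomorphic branch $y_a(x)$ of $A$. A sheet defined on the upper side of a real interval extends continuously to this interval. If it meets no bad point there, its boundary values lie on the nest either everywhere or nowhere. In the first case it continues across the interval by reflection.

To prove Theorem 3, we construct a locally bounded function $U(Y(x))$ whose Laplacian has total mass close to $2\pi\binom m2$. Lemmas 1--3 bound the mass due to the sheets which stay away from the gaps and the small ovals. Lemmas 4--8 show that the other sheets contribute, up to a small error, at most $2\pi$ for each jump of width not in $D$.

\subsection{Lemmas}
Let $W$ be the set of positive integers of the form $d+e$, with $d\in D$ and $-1\leq e\leq3$. Then $1,2,3\in W$ and $|W|\leq5|D|$. Let $Y\subset\C$ be a multiset of at most $m$ points, let $y\notin Y$, and let $d_1\leq\dots\leq d_{|Y|}$ be the distances from $y$ to the points of $Y$. With $j$ ranging from $1$ to $|Y|$, put
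$$F(y,Y)=\sum_{j\in W}\log d_j,\qquad G(y,Y)=\sum_{j\notin W}\log d_j.$$

For a set $Y$, a point $a\in Y$ and any $y\in\C$, let $N(a,y)$ be the number of $b\in Y$ with $|b-a|\leq|y-a|$. Divide the plane into six sectors of angle $\pi/3$ at $y$. If $a$ is the $j$-th nearest point to $y$ in its sector, then $N(a,y)\geq j$. Therefore
\begin{equation}\label{rank}
\sum_{a\in Y}\frac1{N(a,y)}\leq C\log m.
\end{equation}

Put $\kappa(u)=1/(1+e^{-u})$, and
$$\nu_a(t)=1+\sum_{b\in Y\setminus\{a\}}\kappa(t-\log|a-b|),\qquad \phi(\nu)=\sum_{w\in W}\max\Big(0,1-\frac w\nu\Big).$$
The function $\nu_a(t)$ is a smoothed count of the points within distance $e^t$ of $a$. Note that $\phi(1)=0$ and $0\leq\phi'(\nu)\leq|W|/\nu$. Define
$$H(Y)=\sum_{a\in Y}\int_\R\big(\phi(|Y|)\mathbf 1_{t>0}-\phi(\nu_a(t))\big)\,dt,\qquad
U(Y)=\sum_{\{a,b\}\subset Y}\log|a-b|-H(Y).$$
The function $U$ is continuous on sets of given cardinality. For $|Y|=m$ and $x\neq0$,
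\begin{equation}\label{homog}
U(xY)=U(Y)+\Gamma\log|x|,\qquad\Gamma=\binom m2-m\phi(m)\geq\binom m2-m|W|.
\end{equation}

\begin{lemma}
For $y\notin Y$, one has $U(Y\cup\{y\})-U(Y)=G(y,Y)+O(|W|\log^3m)$.
\end{lemma}

{\em Proof:\/}
We must show that the increment of $H$ is $F(y,Y)+O(|W|\log^3m)$. Both are additive in $W$, so we may replace $W$ by a single integer $w\geq1$. Put $\kappa_a=\kappa(t-\log|a-y|)$, let $n(t)$ be the number of $a\in Y$ with $|a-y|\leq e^t$, and set
$$I(t)=\phi\Big(1+\sum_a\kappa_a\Big)+\sum_a\big(\phi(\nu_a+\kappa_a)-\phi(\nu_a)\big).$$
The increment of $H$ differs from $F(y,Y)$ by $\int(\mathbf 1_{n(t)\geq w}-I(t))\,dt$. The term of index $a$ in $I$ lies between $0$ and $\kappa_a/\nu_a$. Since $\nu_a\geq N(a,y)\kappa_a$, inequality (\ref{rank}) gives $0\leq I\leq C\log m$.

Let $T=3\log m$, $n^-=n(t-T)$, $n^+=n(t+2T)$ and $v=n^+-n^-$. Call {\em near\/} the points counted by $n^-$, and {\em far\/} those not counted by $n^+$. Let $e(t)$ be the sum of $\exp(-|t-\log|a-y||)$ over the points with $|t-\log|a-y||\geq T$. Then $\int m^2e(t)\,dt\leq2$. There are three cases.

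If $n^+<w$, the first term of $I$, and the terms with $|a-y|\leq e^{t+T}$, involve only values of $\phi$ at arguments at most $w+2e(t)$. The other terms add up to at most $e(t)$. So $I=O(me(t))$.

If $n^-\geq w$, then for near $a$ we have $\kappa_a=1+O(e(t))$ and $\nu_a=n^-+v_a+O(me(t))$, with $0\leq v_a\leq v$. Up to $O(m^2e(t))$, the first term and the near terms add up to
$$1-\frac w{n^-+1+v'}+\sum_{a\ \mathrm{near}}\frac w{(n^-+v_a)(n^-+v_a+1)}=1+O(v/n^-),$$
where $0\leq v'\leq v$. The far terms add up to at most $e(t)$. Each of the $v$ remaining points has $\nu_a\geq n^-\kappa_a/2$, so it contributes at most $2/n^-$. Together with $I\leq C\log m$, this gives
$$|I-1|\leq C\log m\cdot\log(n^+/n^-)+Cm^2e(t).$$
The integral of $\log(n^+/n^-)$ over the set where $n^-\geq1$ is at most $3T\log m$.

Finally, $n^-<w\leq n^+$ holds on an interval of length at most $3T$. $\Box$

\begin{lemma}
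Let the points $y_a$ of $Y$ be distinct and depend holomorphically on $x$. Suppose that, at some point $x$, the shape of every triple satisfies $\|\lambda'\|\leq\max(\sigma_a,\sigma_b,\sigma_c)$. Then, at this point,
$$|\Delta U(Y)|\leq C|W|\log^4m\,\sum_a\sigma_a^2.$$
\end{lemma}

{\em Proof:\/}
We have $\Delta U=-\Delta H$ and $H=\sum_a\int_1^{|Y|}\phi'(\nu)\,t_a(\nu)\,d\nu$, where $t_a$ is the inverse function of $\nu_a$. Fix $a$. For $b\neq a$, the function $z_b=\log|y_a-y_b|$ is harmonic. Put $u_b=t_a-z_b$ and $p_b=\kappa'(u_b)/\sum_c\kappa'(u_c)$. Differentiate twice the identity $\sum\kappa(u_b)=\nu-1$, and use $|\kappa''|\leq\kappa'$. We get $\nabla t_a=\sum p_b\nabla z_b$ and
$$|\Delta t_a|\leq\sum_bp_b|\nabla z_b-\nabla t_a|^2=\frac12\sum_{b,c}p_bp_c|\nabla(z_b-z_c)|^2.$$
By (\ref{landau}), $|\nabla(z_b-z_c)|^2\leq C(1+|u_b-u_c|)^2(\sigma_a^2+\sigma_b^2+\sigma_c^2)$. Next, $p_c\leq4e^{|u_b|-|u_c|}$. Treating separately the indices with $|u_c|>|u_b|+2\log m$, we obtain $\sum_cp_c(1+|u_b-u_c|)^2\leq C(\log m+|u_b|)^2$. Hence
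$$|\Delta t_a|\leq C\sum_bp_b(\log m+|u_b|)^2(\sigma_a^2+\sigma_b^2).$$
Now $p_b\,d\nu=\kappa'(u_b)\,du_b$, and $\nu\geq\max(1,N\kappa(u_b))$ with $N=N(y_a,y_b)$. Moreover
$$\int_\R\frac{\kappa'(u)(\log m+|u|)^2}{\max(1,N\kappa(u))}\,du\leq\frac{C\log^3m}N,$$
as one sees using $\kappa'\leq\kappa$ for $|u|\leq2\log m$, and $\kappa'\leq e^{-|u|}$ elsewhere. Therefore
$$|\Delta H|\leq C|W|\log^3m\sum_{a\neq b}\frac{\sigma_a^2+\sigma_b^2}{N(y_a,y_b)}.$$
The sum of $1/N(y_a,y_b)$ over $b$ is clearly $O(\log m)$. So is the sum over $a$, by (\ref{rank}). $\Box$

\medskip
The point of the next lemma is that a bad point costs only a power of $\log m$, although there are $m$ sheets. We denote the upper half-plane by $\HH$.

\begin{lemma}
At almost every $x\in\HH$, one can declare $O(\log m)$ sheets {\em exceptional\/}, and attach a number $\sigma_a(x)\geq0$ to each sheet, so that:

(1) the shape of any three non-exceptional sheets satisfies $\|\lambda'(x)\|\leq\max(\sigma_a,\sigma_b,\sigma_c)$;

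(2) $\int_\HH\sum_a\sigma_a^2\leq Cs\log^2m$.
\end{lemma}

{\em Proof:\/}
For $\beta\in Z$ and an integer $l\geq0$, let $r_l(\beta)\in[0,\infty]$ be the least radius of a closed disc about $\beta$ containing at least $2^l$ points of $Z$. When $2^l\leq|Z|$, which holds for $O(\log m)$ values of $l$, the function $r_l$ is finite and 1-Lipschitz. For each such $l$, go through these discs by increasing radius, keeping those disjoint from the discs already kept. Call the centres of the kept discs {\em $l$-centres\/}. There are at most $s/2^l$ of them. To each $\beta$ we assign an $l$-centre $\zeta=\zeta_l(\beta)$ with $r_l(\zeta)\leq r_l(\beta)$ and $|\zeta-\beta|\leq2r_l(\beta)$.

{\em Data attached to a sheet.\/}
For a sheet $a$ at $x$, let $d=d_a$ be the largest radius such that $a$ continues over $\DD(x,d)\cap\overline\HH$ without meeting a bad point. (Here $\DD(x,d)$ is the open disc.) If $d<\infty$, the sheet reaches a bad point over some $\beta\in Z$ with $|x-\beta|=d$. For given $x$ and $\beta$, this happens to at most two sheets. Define $l$ by $r_l(\beta)\leq d<r_{l+1}(\beta)$, and put $\zeta=\zeta_l(\beta)$.

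Call $a$ {\em ordinary\/} if $d$ is within a factor 100 of one of the numbers $r_l(\beta)$, $r_{l+1}(\beta)$, $|\im\zeta|$. Otherwise, attach to $a$ the disc $\DD(\xi,R)$, where
$$(\xi,R)=\begin{cases}\big(\zeta,\ \frac12\min(r_{l+1}(\zeta),|\im\zeta|)\big)&\text{if }|\im\zeta|>100d,\\[2pt]
\big(\re\zeta,\ \frac12r_{l+1}(\zeta)\big)&\text{if }|\im\zeta|<d/100.\end{cases}$$
Then $|x-\xi|\asymp d$ and $|x-\xi|<R\leq\infty$, and the disc contains fewer than $2^{l+1}$ points of $Z$. So, as $x$ and $a$ vary, there are $O(s\log m)$ pairs formed by an attached disc and a point of $Z$ in it.

For given $x$ and $l$, all the non-ordinary sheets have the same $\zeta$. Indeed, take two of them, with $d\leq d'$. The kept discs about $\zeta$ and $\zeta'$ both lie in $\DD(\beta',3d')$, which has fewer than $2^{l+1}$ points of $Z$; so they coincide.

A sheet is {\em exceptional\/} if it arrives off the nest when continued along one of the following paths: the vertical segment from $x$ to $\R$; or one of the two arcs from $x$ to $\R$ of a circle about $\xi$, where $\xi$ is a real centre attached to some sheet at $x$. There are $O(\log m)$ such paths. For almost every $x$ they avoid the branch values, and each gives at most two exceptional sheets.

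{\em Bounds for a triple.\/}
For each non-exceptional triple, we bound $\|\lambda'(x)\|$ and charge the bound to one of the three sheets. The number $\sigma_a(x)$ will be the largest charge received by $a$.

Let $a$ be the sheet of the triple with the least $d=d_a$. By reflection, the three sheets extend to $\DD(x,d)$, where they remain distinct. So $\|\lambda'\|\leq C/d$, and we may assume $d<\infty$. If $a$ is ordinary, charge this bound to $a$. For a given $\beta$, the point $x$ then lies in one of $O(\log m)$ annuli of bounded modulus about $\beta$. These charges contribute $O(s\log m)$ to the integral in (2).

Otherwise, let $\DD(\xi,R)$ be the disc attached to $a$, and put $h^*=\log(R/|x-\xi|)$. Consider the points $x'=\xi+(x-\xi)e^z$. Let $h\leq h^*$ be the largest number such that the three sheets continue, without meeting a bad point,
\begin{itemize}
\item over the disc $|z|<h$, if $\xi\notin\R$ (then $x'$ stays in $\HH$);
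\item over the half-annulus $|\re z|<h$, $\im x'\geq0$, if $\xi\in\R$.
\end{itemize}
In the second case, they extend by reflection to the whole annulus. In both cases, the Schwarz-Pick lemma in the variable $z$, combined with the bound $C/d$, gives
$$\|\lambda'(x)\|\leq\frac C{|x-\xi|\,(1+h)}.$$
If $h=h^*$, charge this to $a$. For given $\beta$ and $l$, its square has a bounded integral over $\DD(\xi,R)$. These charges also contribute $O(s\log m)$.

If $h<h^*$, charge it to a sheet which is stopped at a bad point, lying over some $\beta'\in\DD(\xi,R)$. It remains to see that a given disc and a given $\beta'$ contribute $O(\log m)$. For real $\xi$, at most two sheets at $x$ are concerned, and $h=|\log(|x-\xi|/|\beta'-\xi|)|$; the contribution is $O(1)$. For non-real $\xi$, we have $x=\xi+(\beta'-\xi)e^{-z}$ with $|z|=h$. A value of $z$ determines $x$ and at most two sheets, and for each $x$ we need only one value of $z$ per sheet. So the set $E$ of these values meets each vertical line in length at most $2\pi m$. The contribution is at most
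$$C\int_E\frac1{(1+|z|)^2}\leq C\int_0^\infty\min\Big(\frac1{1+u},\frac m{(1+u)^2}\Big)du=O(\log m).\qquad\Box$$

\begin{definition}
A {\em piece\/} $\Omega$ is a disc $|x-\xi|<R$, or an annulus $R'<|x-\xi|<R$, with finite positive radii. We write $\Omega_j$ for the domain obtained on replacing $R$ by $2^jR$ and $R'$ by $2^{-j}R'$. We require that either $\xi\in\R$ (the piece is {\em real\/}), or $\Omega_8\cap\R=\emptyset$. The {\em base point\/} is $\xi$ for a disc, and $\xi+i\sqrt{RR'}$ for an annulus.

A {\em cutoff\/} on $\Omega$ is a smooth function $\chi:\C\to[0,1]$, compactly supported in $\Omega_1$, such that $|\nabla\chi|^2+|\nabla^2\chi|\leq C\sum_iR_i^{-2}\mathbf 1_{\DD(\xi_i,R_i)}$ for some family of at most $C$ discs.
\end{definition}

For a cutoff, the integrals $\int|\Delta\chi|$, $\int|\nabla\chi|^2$ and $\int_\R|d\chi|$ are $O(1)$. A product of two cutoffs is a cutoff on either piece, with a larger constant.

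\begin{lemma}
Let $X\subset\C$ be finite and invariant under conjugation. There are $O(|X|+1)$ pieces with $\Omega_8\cap X=\emptyset$, and cutoffs on them, whose sum is at most $1$, and equals $1$ outside a prescribed neighbourhood of $X\cup\{\infty\}$.
\end{lemma}

{\em Proof:\/}
We may assume $|X|\geq2$. Let $L=2^{20}$. Call a non-empty $X'\subset X$ a {\em cluster\/} if $\dist(X',X\setminus X')>L^3\diam X'$; this includes $X$ and the single points. Two clusters are nested or disjoint, so there are at most $2|X|$ of them. Pick a point of each cluster $X'$. Let $\xi$ be its real part if $X'$ is self-conjugate, and the point itself otherwise. The {\em neck\/} of $X'$ is the annulus
$$L\diam X'<|x-\xi|<\dist(X',X\setminus X')/L.$$
Replace the radii $0$ and $\infty$ by very small and very large ones. This gives pieces whose domains $\Omega_1$ are disjoint. Take on each a radial cutoff equal to 1 on $\Omega$.

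Let $x\notin X$ lie in no neck, and put $d(x)=\dist(x,X)$. The set $X\cap\DD(x,L^4d(x))$ has diameter at least $d(x)/L^2$, for otherwise it would be a cluster with $x$ in its neck. Comparing with a twice punctured plane, we see that the hyperbolic density of $\C\setminus X$ is at least $c/d(x)$ on $\DD(x,d(x)/2)$. The hyperbolic area of $\C\setminus X$ is $2\pi(|X|-1)$. Hence a maximal disjoint family of discs $\DD(x,d(x)/L^2)$, centred at such points, has $O(|X|)$ members.

The corresponding discs $\DD(x,d(x)/L)$ cover all such points, with bounded overlap. If one of them is too close to $\R$ to be a piece, replace it by $\DD(\re x,2^9d(x)/L)$. A Whitney partition of unity on these discs splits what the radial cutoffs leave over. $\Box$

\begin{lemma}
Let $\Omega$ be a piece, and let $\lambda$ be single-valued and holomorphic on $\Omega_8$, omitting $0$ and $1$. If $|\lambda|\leq1$ at the base point, then $|\lambda|\leq C$ on $\Omega_6$.
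\end{lemma}

{\em Proof:\/}
For a disc, this is Schottky's theorem. For an annulus, the image of each boundary circle of $\Omega_7$ has bounded hyperbolic length. Suppose that $\log|\lambda|$ takes both large positive and large negative values on $\Omega_7$. By the maximum principle and (\ref{landau}), it is then greater than $1$ on one circle and less than $-1$ on the other. This forces $\lambda$ to take the value 1. So $\log|\lambda|$ is bounded on one side on $\Omega_7$.

If $\log|\lambda|+C>0$, Harnack's inequality bounds the mean of this function on the middle circle. Its means on concentric circles are positive, and affine in the logarithm of the radius, so they are all bounded. Harnack's inequality now gives the claim. $\Box$

\medskip
We use Lemma 5 as follows. Let $p$ and $u_1,u_2,\dots$ be holomorphic on $\Omega_8$, with everywhere distinct values, the $u_j$ being numbered by increasing distance from $p$ at the base point. Then the $j$-th smallest of their distances to $p$ is $\asymp|u_j-p|$ throughout $\Omega_6$. This remains true if some $u_j$ are repeated.

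Let now $\Omega$ be a real piece with $\Omega_8\cap Z=\emptyset$. For a disc or annulus $\Theta$ with real centre, write $\Theta^+=\Theta\cap\HH$, and call {\em edges\/} the one or two components of $\Theta\cap\R$. The $m$ sheets are single-valued and distinct on $\Omega_8^+$. Those which lie on the nest over every edge are {\em passive\/}; they extend by reflection to $\Omega_8$. Let $P$ be their set. The other sheets are {\em active\/}, and there are at most four of them. Let $Q$ be the part of $A$ over $\Omega_8$ that remains when the passive sheets are removed.

Choose once and for all a point $x_\gamma$ in each jump $\gamma$. Let $\omega$ be the hyperbolic area form of $\C\setminus\{0,1\}$, and let $\omega_0$ be the spherical area form of density $\frac12\Delta\log(1+|\lambda|^2)$. One has $\omega_0\leq C\omega$.

\begin{lemma}
Let $\Theta\subset\Omega_8$ be a disc or an annulus with real centre, and let $Q'$ be a conjugation-invariant union of components of $Q$ over $\Theta$. Let $p\neq u$ be passive sheets. Let $\lambda$ range over one of the two families
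$$\text{\rm(a)}\quad\frac{y_a-p}{u-p},\qquad\qquad\text{\rm(b)}\quad\frac{y_a-p}{y_b-p}\quad(a\neq b),$$
where $y_a,y_b$ are the sheets of $Q'$ over $\Theta^+$. Then, for every smooth $\psi\geq0$ compactly supported in $\Theta$,
$$\sum_\lambda\int_{\Theta^+}\psi\,\lambda^*\omega\leq2\pi\sum_\gamma\psi(x_\gamma)+C\sum_\lambda\int_{\Theta^+}|\nabla\psi|\,\|\lambda'\|+C\int_\R|d\psi|.$$
In case {\rm(a)}, the sum over $\gamma$ is empty. In case {\rm(b)}, it runs over the jumps with closure in $\Theta$ whose two ramification points lie on $Q'$, on opposite sides of $p$. The same inequality holds with $\omega_0$ in place of $\omega$.
\end{lemma}

{\em Proof:\/}
Lift each $\lambda$ to a map $\tau:\Theta^+\to\HH$. The form $\eta=d\re\tau/\im\tau$ is a primitive of $\omega$, of hyperbolic norm 1. Its integral along a path contained in a geodesic depends only on the ends, and has absolute value at most $\pi$. If $\iota$ is an orientation-reversing isometry of $\HH$, then $\eta+\iota^*\eta$ has a bounded primitive, namely a multiple of the argument of a real affine function of $\tau$.

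Apply Stokes' formula to $\psi\,\tau^*\eta$. Small half-circles about the real branch values do not contribute, since their images have hyperbolic length tending to 0. It remains to estimate the integral of $\psi\sum\tau^*\eta$ along an edge. A form with a bounded primitive contributes $O(\int_\R|d\psi|)$.

Along the edge, either all sheets of $Q'$ are real and distinct, or there are two special ones. These are conjugate over the gaps, and are the two arcs of a small oval between the gaps; the others lie on the nest. There are three kinds of functions $\lambda$.

If $\lambda$ involves no special sheet, it is real along the edge. So $\tau$ stays in a geodesic, and $\tau^*\eta$ has a bounded primitive.

If $\lambda$ involves one special sheet, pair it with the function $\tilde\lambda$ obtained by exchanging the special sheets. Both omit $0,1,\infty$ on the edge. They are conjugate over the gaps and real elsewhere. Choose a lift $\iota$ of the complex conjugation such that $\tau=\iota\tilde\tau$ over one gap. Over an adjacent oval, $\tau$ and $\iota\tilde\tau$ move in the same geodesic, which projects injectively to a real interval. So they meet again at the other end, and coincide over the next gap. Hence $\tau^*\eta-(\iota\tilde\tau)^*\eta$ has a bounded primitive, and so does $\tau^*\eta+\tilde\tau^*\eta$.

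In case (b), two functions involve both special sheets. Such a $\lambda$ tends to 1 at the branch values. It is real over the ovals, and equals $\exp(2i\arg(y_a-p))$ over the gaps. The unit circle minus the point 1 is a complete geodesic. So, between consecutive branch values, $\tau$ moves in a geodesic. It returns to the ideal point from which it started, unless the interval is one of the jumps $\gamma$ of the statement. Thus a primitive of $\tau^*\eta$ differs by $O(1)$ from a step function with steps of size at most $\pi$ at the points $x_\gamma$. This proves the inequality for $\omega$.

Finally, $\omega_0-\omega=d{*}dv$, where
$$v=\tfrac12\log(1+|\lambda|^2)-\log\big(\rho(\lambda)\,|\lambda|\,|\lambda-1|\big).$$
In the standard coordinate $q$ at each cusp, $v-\log\log(1/|q|)$ is smooth; so $dv$ has bounded hyperbolic norm. The function $v$ is invariant under the reflections in the real axis and in the unit circle. Hence $*dv$ vanishes along these curves and cancels for conjugate paths. Replacing $\eta$ by $\eta+*dv$ therefore adds no edge term. $\Box$

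\medskip
Apply case (a) with $\Theta=\Omega_8$, taking for $\psi$ the square of a radial function equal to 1 on $\Omega_6$. The left side is finite, as $\lambda$ is algebraic. By the Cauchy-Schwarz inequality, the shape of one active and two passive sheets satisfies
\begin{equation}\label{energy}
\int_{\Omega_6^+}\|\lambda'\|^2\leq C.
\end{equation}

\begin{lemma}
Any cutoff on $\Omega$ is a sum of $O(1)$ cutoffs on pieces $\Omega'$, with $\Omega'_8\subset\Omega_4$, having the following property. If $\Omega'$ is real, then every connected component of $Q$ over $\Omega'_6$ has an {\em anchor\/} $p\in P$ such that $|y-p|\leq C\dist(y,P)$ throughout the component. Moreover, one of the following holds throughout the component:

{\rm(i)} $|y-p|\asymp|u-p|$ for a fixed $u\in P$;

{\rm(ii)} for a fixed set $B\subset P$, one has $|u-p|\leq|y-p|/100$ if $u\in B$, and $|u-p|\geq100\,|y-p|$ if $u\in P\setminus B$.
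\end{lemma}

{\em Proof:\/}
Call {\em bands\/} the one or two components of $\Omega_6\setminus\Omega_4$, and {\em marked points\/} the top points of the boundary circles of $\Omega_5$. For each marked point and each active sheet, pick a passive sheet nearest to it at that point. This gives a set $P_0$ of at most 8 sheets.

{\em Step 1: over $\Omega_5$, one has $\dist(y,P_0)\leq C\dist(y,P)$ on $Q$.\/}
Given $u\in P\setminus P_0$, let $p\in P_0$ be nearest to $u$ at the base point. By Lemma 5, $|u-p|\leq C\dist(u,P_0)$ on $\Omega_6$. At a marked point, $\dist(u,P_0)\leq2|u-y_a|$ for every active $y_a$. So $\lambda_a=(p-u)/(y_a-u)$ is bounded there and, by Schottky's theorem, on a disc of comparable size around it.

By (\ref{landau}) and (\ref{energy}), the function $\log(1+\log^+|\lambda_a|)$ has a bounded Dirichlet integral. Trudinger's inequality bounds the mean of $\log^+|\lambda_a|$ over the upper half of each band. The sum $\sum_a\log^+|\lambda_a|$ extends to a subharmonic, conjugation-invariant function on $\Omega_8$. It is therefore bounded on $\partial\Omega_5$, hence on $\Omega_5$. This gives $|y-p|\leq C|y-u|$.

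{\em Step 2.\/}
Let $p\in P_0$, $u\in P\setminus\{p\}$, and $\lambda=(y-p)/(u-p)$. Call the pair $(p,u)$ {\em visible\/} if $|\log|\lambda||\leq K$ on some active sheet at some marked point, where $K$ is a large absolute constant. We claim that for an invisible pair, $|\log|\lambda||\geq5$ on $Q$ over $\Omega_4$.

By (\ref{energy}), each band contains a concentric upper half-circle on which every branch of $\lambda$ has bounded hyperbolic length. The same bound holds on the segment joining its top to the marked point. If $K$ is large, (\ref{landau}) gives $|\log|\lambda||>5$ over these half-circles, and by symmetry over the full circles. Consider the part of $Q$, over the region bounded by these circles, where $|\log|\lambda||<5$. The function $\lambda$ maps it properly to the annulus $|\log|\lambda||<5$ and omits the value 1. So this part is empty.

{\em Step 3: there is a list of $O(1)$ pairs such that, for every visible $(p,u)$, some listed $(p,u')$ satisfies $|u-p|\asymp|u'-p|$ on $\Omega_5$.\/}
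Fix $p$, an active sheet and a marked point. Among the $u$ which they make visible, let $u_0$ be nearest to $p$ at the base point. The harmonic function $\log|(u-p)/(u_0-p)|$ is at least $-C$ on $\Omega_6$ by Lemma 5, and at most $2K$ at the marked point. For a disc, Harnack's inequality finishes the proof.

For an annulus, Harnack's inequality bounds this function near the circle through the marked point. It therefore bounds the winding number of $(u-p)/(u_0-p)$. If $u$ and $u'$ give the same winding number, then $\log|(u-p)/(u'-p)|$ has the same bounded mean on all concentric circles. It is bounded on one side by Lemma 5, hence bounded on $\Omega_5$.

{\em Step 4.\/}
Add to the list all pairs of distinct elements of $P_0$. For each listed pair, push the measure $\lambda^*\omega_0$ down from $Q$ to $\Omega_4$. Let $\mu$ be the sum of these measures and of the normalized area measures of the components of $\Omega_4\setminus\Omega_2$. It has no atoms, and its mass is $O(1)$ by (\ref{energy}).

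Fix a small absolute $\varepsilon>0$. By the Vapnik-Chervonenkis theorem, a conjugation-invariant set $X$ of $O(1)$ points meets all discs and annuli of mass at least $\varepsilon$. Apply Lemma 4 to $X$, and complete the partition of unity with tiny discs about the points of $X$. Multiply by the given cutoff, and discard the zero products. All the remaining pieces have $\mu(\Omega'_8)<\varepsilon$. They satisfy $\Omega'_8\subset\Omega_4$, since otherwise $\Omega'_8$ would cross a component of $\Omega_4\setminus\Omega_2$ and contain a definite fraction of its area.

Let $\Omega'$ be real, and let $\lambda$ come from a listed pair. In each component of $\Omega'_8\setminus\Omega'_7$, choose a concentric circle over which the image of $Q$ under $\lambda$ has spherical length $O(\sqrt\varepsilon)$. These images form at most 8 closed curves. They lie in at most 8 disjoint spherical discs of radius $O(\sqrt\varepsilon)$. Outside these discs, the number of preimages over the region bounded by the circles is constant. It is zero, because the area is small. So $\lambda$ maps each component of $Q$ over $\Omega'_6$ to a set of spherical diameter $O(\sqrt\varepsilon)$.

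Let $p\in P_0$ be nearest to $y$ at one point of the component. Then $|y-p|\leq2\dist(y,P_0)$ on the whole component, and $p$ is an anchor by Step 1. Let $u\in P\setminus\{p\}$. By Steps 2 and 3, if $\varepsilon$ is small, the ratio $|y-p|/|u-p|$ is either $\asymp1$ throughout, or at least $100$ throughout, or at most $1/100$ throughout. This gives (i) or (ii). $\Box$

\begin{lemma}
Let $\chi$ be a cutoff on the real piece $\Omega$, and put $V(x)=U(Y(x))-U(P(x))$. Then
$$\int V\Delta\chi\leq2\pi\sum_\gamma\chi(x_\gamma)+C|W|\log^3m,$$
where $\gamma$ runs over the jumps whose width is not in $D$.
\end{lemma}

{\em Proof:\/}
It suffices to prove this for each cutoff $\psi$, on a piece $\Omega'$, given by Lemma 7. Write $f\equiv f'$ if, on $\Omega'_6$, the difference $f-f'$ is a harmonic function plus $O(|W|\log^3m)$. Then $\int(f-f')\Delta\psi=O(|W|\log^3m)$. For any numbering $y_1,y_2,\dots$ of the points of $Q$ over $x$, Lemma 1 gives
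\begin{equation}\label{sumG}
V\equiv\sum_iG(y_i,P\cup\{y_1,\dots,y_{i-1}\}).
\end{equation}
If $\Omega'$ is not real, all sheets are single-valued and distinct on $\Omega'_8$. Then $F+G$ is harmonic and $F\equiv0$ by Lemma 5, so $V\equiv0$.

Assume that $\Omega'$ is real. As $V(\bar x)=V(x)$, we may take $\psi$ invariant under conjugation. Give the same data in Lemma 7 to conjugate components. Let $Q_B$ be the union of the components of type (ii) with a given set $B$. Replacing 100 by 10, we may give them a common anchor.

{\em Ordering the active points.\/}
Give the points of $Q_B$ the {\em index\/} $|B|$. Give the points of a component of type (i) the index $j-\frac12$, where $u$ is the $j$-th element of $P$ by distance from $p$ at the base point of $\Omega'$ ($p$ being the first). By Lemma 5, for a point $y$ of index $n$ and anchor $p$, at least $\lceil n\rceil$ passive points lie within $C|y-p|$ of $p$, and at most $\lfloor n\rfloor$ lie within $|y-p|/C$.

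Arrange the curves $Q_B$ and the components of type (i) in a fixed order, by non-decreasing index. Number the points over $x$ accordingly, and inside each $Q_B$ by increasing distance from the anchor. Let $p_i$ be the anchor of $y_i$; it is a sheet independent of $x$. Then
\begin{equation}\label{order}
|y_j-p_j|\leq C|y_i-p_j|\qquad\text{for }j<i.
\end{equation}
Indeed, suppose that $|y_i-p_j|$ is much smaller than $|y_j-p_j|$. Then so are $|y_i-p_i|$ and $|p_i-p_j|$. The indices $n$ of $y_i$ and $n'\leq n$ of $y_j$ must then satisfy $\lceil n\rceil\leq\lfloor n'\rfloor$. So both points have type (ii), with the same $B$. This contradicts the numbering inside $Q_B$.

{\em Replacing points by anchors.\/}
In the $i$-th term of (\ref{sumG}), replace each distance $|y_i-y_j|$ by $\max(|y_i-y_j|,\dist(y_i,P))$. Only the three smallest distances can change, and $1,2,3\in W$; so $G$ is unchanged. The new distance is at most $C|y_i-p_j|$ by (\ref{order}). It is at least $|y_i-p_j|/C$, because
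$$|y_j-p_j|\leq C\dist(y_j,P)\leq C|y_i-y_j|+C\dist(y_i,P).$$
Let $P_i$ be the multiset obtained by adding $p_1,\dots,p_{i-1}$ to $P$. We have shown that $V\equiv\sum G(y_i,P_i)$. The function $\sum_i\sum_{u\in P}\log|y_i-u|$ is harmonic. Hence
$$V\equiv\sum_iT_i,\qquad T_i=\sum_{j<i}\log|y_i-p_j|-F(y_i,P_i).$$

Put $z_i=\log|y_i-p_i|$. For $u\in P$, we have $|y_i-u|\asymp\max(|y_i-p_i|,|u-p_i|)$. By Lemma 5, it follows that $T_i\equiv0$ for a point of type (i). For a point of $Q_B$, let $b_i$ be the number of elements of $P_i$ lying in $B$. We get in the same way
$$T_i\equiv c_iz_i,\qquad c_i=b_i-|B|-|W\cap[1,b_i]|.$$
For consecutive points of $Q_B$ we have $b_{i+1}=b_i+1$, and this number lies between $|B|+1$ and $|B|+3$. The difference $c_{i+1}-c_i$ is $0$ if $b_{i+1}\in W$, and $1$ otherwise.

{\em The contribution of $Q_B$.\/}
Let $q$ be the degree of $Q_B$ and $p$ its anchor. Let $S_j$ be the sum of the $j$ largest of its numbers $z_i$. The functions $S_j$ are subharmonic, and $S_q$ is harmonic. By summation by parts, $\sum c_iz_i$ is a multiple of $S_q$ plus a sum of some of $S_1,\dots,S_{q-1}$. If $|B|+1$, $|B|+2$, $|B|+3$ all belong to $W$, none of the latter occurs, and $Q_B$ contributes nothing.

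Assume the contrary. Since $\int S_j\Delta\psi\geq0$, the contribution is at most $\int(S_1+\dots+S_{q-1})\Delta\psi$. Now
$$S_1+\dots+S_{q-1}=\sum_{\{a,b\}}\max(z_a,z_b)=\frac12\sum_{\{a,b\}}\log\big(|y_a-p|^2+|y_b-p|^2\big)+O(1).$$
The integral of the last sum against $\Delta\psi$ is the left side of Lemma 6 (b), for $\omega_0$, $Q'=Q_B$ and $\Theta=\Omega'_6$. (Passing to the upper half is compensated by passing to ordered pairs.)

The error terms in that lemma are $O(\log m)$. Indeed, there are fewer than $m^2$ jumps, so the argument for (\ref{energy}) gives $\int\|\lambda'\|^2\leq Cm^2$ over the upper half of $\Omega'_1$. Consider one of the discs, of radius $R_i$, that carry $\nabla\psi$. Where $\im x<R_i/m^2$, use this bound and the Cauchy-Schwarz inequality. Elsewhere use $\|\lambda'\|\leq C/\im x$.

Finally, let $\gamma$ be a jump counted in Lemma 6 (b). Its two ramification points lie on opposite sides of every sheet of $B$, and on the same side of every other passive sheet. At most two active sheets lie on the nest over $\gamma$. So the width of $\gamma$ is $|B|$, $|B|+1$ or $|B|+2$. If it were in $D$, then $|B|+1$, $|B|+2$, $|B|+3$ would be in $W$. Hence it is not in $D$. Each jump is counted for at most one $B$, and the lemma follows. $\Box$

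\subsection{Proof of Theorems 1, 2 and 3}

{\em Proof of Theorem 3:\/}
Near a branch value, apply Lemma 1, taking for $y$ one of the two colliding points. As $1\in W$, we find that $U(Y(x))$ equals a constant plus $O(|W|\log^3m)$ there. By (\ref{homog}), $U(Y(x))-\Gamma\log|x|$ has a limit at infinity.

Apply Lemma 4 to $Z$, with a sufficiently small neighbourhood of $Z\cup\{\infty\}$. Let $\chi_\Omega$ be the cutoffs and $\theta$ their sum. The preceding remarks give
\begin{equation}\label{total}
\int U(Y(x))\,\Delta\theta=2\pi\Gamma+O(s|W|\log^3m).
\end{equation}
For a real piece, let $P_\Omega$ be its set of passive sheets and $V_\Omega$ the function of Lemma 8. For a non-real piece, put $P_\Omega=Y$ and $V_\Omega=0$. The left side of (\ref{total}) equals
$$\sum_\Omega\int\chi_\Omega\,\Delta U(P_\Omega)+\sum_\Omega\int V_\Omega\,\Delta\chi_\Omega.$$

Let $\rho_\Omega$ be the hyperbolic density of $\Omega_8$; one has $\int_{\Omega_1}\rho_\Omega^2=O(1)$. Every triple in $P_\Omega$ satisfies $\|\lambda'\|\leq\rho_\Omega$. So we can apply Lemma 2, using $\rho_\Omega$ for the exceptional sheets and the numbers of Lemma 3 for the others. The lower half-plane is treated by symmetry. There are $O(s)$ pieces and $\theta\leq1$, so the first sum is at most
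$$C|W|\log^4m\,(s\log m+s\log^2m).$$
Let $J$ be the number of jumps whose width is not in $D$. By Lemma 8, the second sum is at most $2\pi J+Cs|W|\log^3m$. Hence $J\geq\Gamma-Cs|W|\log^6m$. We conclude by (\ref{homog}), since $|W|\leq5|D|$ and $s=3m+2\delta$. $\Box$

\medskip
{\em Proof of Theorem 1:\/}
A vertical line meeting a small oval crosses the nest in exactly $m-2$ points. These lie successively on $O_0,\dots,O_{k-2}$, then on $\mathcal J$ if $m$ is odd, then on $O_{k-2},\dots,O_0$. So a ramification point on an oval of level $i$ has position $k-1-i$ or $m-k-1+i$. A jump between two ovals with levels in $S$ therefore has its width in $D(S)$.

Apply Theorem 3 with $D=D(S)$. Each jump that it counts has an end on an oval whose level is not in $S$, and each oval is adjacent to at most two jumps. This gives the inequality. The other statements follow, as $\sum n_i\leq m^2/2$. $\Box$

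\medskip
{\em Proof of Theorem 2:\/}
By Theorem 1, all limit points lie in the simplex. For the converse we use Hilbert's construction \cite{hi}, and keep track of the levels.

Let $E$ be an ellipse. According to the parity of $m$, start with a conic $A_2$ or an $M$-cubic $A_3$, whose oval cuts $E$ transversally in 4, respectively 6, points. Suppose that $A_j$ is an $M$-curve of degree $j$ with an empty oval $V_j$ that cuts $E$ in $2j$ points, in the same order on both curves. Then $V_j\cup E$ is a cyclic chain of $2j$ bigons. Choose $j+2$ lines cutting $E$ in $2j+4$ distinct points, all on the side of one bigon, which encloses no oval. Define $A_{j+2}$ by the equation
$$A_jE+tL_1\cdots L_{j+2}=0.$$
For small $t$ of the suitable sign, each bigon gives rise to an oval. The number of components grows by $2j-1$, so $A_{j+2}$ is an $M$-curve. The chosen bigon gives the oval $V_{j+2}$.

For $j\geq4$, one of the $2j$ new ovals follows the long arc of $E$. The other $2j-1$ are empty, and lie alternately inside and outside $E$; we always take $V_{j+2}$ among these. Call the step $j$ {\em outer\/} or {\em inner\/} according as the bigon which gave $V_j$ was outside or inside $E$. The type of each step can be chosen freely.

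In an outer step, the long oval surrounds $E$ and the new empty ovals, but no older empty oval lying outside $E$. In an inner step, it lies inside $E$ and surrounds the older ovals lying there, but no new one. So $A_m$ has $k-2$ nested long ovals. All of them surround an oval born at the first step inside $E$, and $A_m$ has a deep nest.

The step $j$ leaves $j+O(1)$ empty ovals on each side of $E$. In $A_m$, the level of those outside $E$ is the number of outer steps $j'\leq j$. The level of those inside $E$ is $k-2$ minus the number of inner steps $j'\leq j$.

Given a point of the simplex, make exactly $r$ outer steps $j_0<\dots<j_{r-1}$, with
$$j_i=m\sqrt{2(t_0+\dots+t_i)}+O(r).$$
Then all empty ovals inside $E$ have level at least $r$. With $j_{-1}=0$, we get for $i<r$
$$n_i=\frac{j_i^2-j_{i-1}^2}4+O(m)=t_i\,g+O(rm).$$
Exchanging outer and inner steps gives the statement for the innermost levels. $\Box$

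\end{document}
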